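\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\CP}{{\mathbb {CP}}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\sN}{{\mathsf N}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[Sharpness and the local Petrovskii condition]{Smooth sharpness and the
local Petrovskii condition at arbitrary singular points of wavefronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every local $C^\infty$-lacuna of a hyperbolic operator with
constant coefficients is a holomorphic one, without any restrictions on the
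dimension, the characteristics, the lower order terms, or the point of the
wavefront. The local Petrovskii condition of Atiyah, Bott and G\aa rding for a
homogeneous hyperbolic operator in $\R^N$ is shown to be equivalent, at all
points, to the $C^\infty$-sharpness of the fundamental solution of its
$(N-2)$-th power.

For strictly hyperbolic operators of order $m$ with smooth variable
coefficients, we prove that the Petrovskii condition is necessary and
sufficient for $C^\infty$-sharpness at all points of finite type. At versal
points it follows already from the boundedness of the derivatives of orders up
to $\max(1,\lceil m-1-N/2\rceil)$. This number does not depend on the
singularity, and is the best possible if $m>1+N/2$.
\end{abstract}
\maketitle

\section{Introduction}

The fundamental solution of a hyperbolic equation is singular on its wavefront,
but the singularity can be invisible to an observer approaching the front from
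one side. The front is then called {\em sharp} from this side; otherwise one
speaks of {\em diffusion}. The theory of lacunas, founded by I.G.~Petrovskii
\cite{Pet} and developed by M.F.~Atiyah, R.~Bott and L.~G\aa rding \cite{ABG1},
\cite{ABG2}, \cite{Gar}, explains sharpness by a condition on certain homology
classes. We study the converse problem: can a front be sharp for any other
reason, and how weak can diffusion be?
\medskip

Let $P(D)$, $D=\frac1i\frac{\partial}{\partial y}$, be an operator of order $m$
with constant coefficients in $\R^N$, $N\ge3$, which is hyperbolic in the sense
of G\aa rding with respect to a covector $\theta$. Denote by $a$ its principal
part, and by $E(P)$ its fundamental solution supported in the propagation cone
$K$. This solution is analytic outside the {\em wavefront} $W\subset K$ defined
in \cite{ABG1}. The set $W$ is a closed semialgebraic cone of positive
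codimension containing $\partial K$. It depends only on $a$, and is the same
for all powers of $a$.

A {\em local component} at a point $y^0\in W$ is a connected component of the
complement of $W$ in a small ball centered at $y^0$. By the conic structure of
semialgebraic sets, it stays connected when the ball is decreased.

\begin{definition} \rm
A local component $L$ at $y^0$ is a {\em local $C^\infty$-lacuna} of $P$ if,
close to $y^0$, the function $E(P)|_L$ has a $C^\infty$ extension to the closure
of $L$. It is a {\em holomorphic local lacuna} if this function has a
holomorphic extension to a neighborhood of $y^0$.
\end{definition}

\subsection{Previous results on the criteria of sharpness}

At non-singular points of the front of a strictly hyperbolic operator the
problem was solved by A.M.~Davydova \cite{Dav} and V.A.~Borovikov \cite{Bor}.
Either the front is holomorphically sharp, or diffusion is present already in
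the leading term of the singularity. This term has the exponent
\begin{equation}\label{gamma}
\gamma=m-1-N/2 .
\end{equation}
Namely, it is proportional to $t^\gamma$, where $t$ is the distance from the
front, or to $t^\gamma\log t$ if $\gamma\in\Z_{\ge0}$.

For arbitrary points, a {\em local Petrovskii condition} was introduced in
\cite{ABG2}, together with the implications
$$
\mbox{local Petrovskii condition}\ \Rightarrow\ \mbox{holomorphic lacuna}\
\Rightarrow\ C^\infty\mbox{-lacuna}
$$
and the conjecture that the first of them can be reversed. V.A.~Vassiliev
\cite{V86} proved this conjecture for points of finite type of strictly
hyperbolic operators. At more degenerate points the condition can be stronger
than the sharpness of a single fundamental solution, see \cite[Ch.~IV]{APLT}.
The second implication was reversed in \cite{V92} for simple singularities with
versal generating families. Already for the next, parabolic, singularities the
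lists of \cite{V16}, \cite{V25} are lists of holomorphic lacunas, and the
diffusion established in \cite{V20} is the absence of a holomorphic extension.
For operators with smooth variable coefficients only the $C^\infty$ notion makes
sense. G\aa rding \cite{Gar} carried the Petrovskii condition over to them as a
sufficient condition of sharpness.

\subsection{Operators with constant coefficients}

For a function or vector function $u$ we write
$|u|_k(y)=\sum_{|\nu|\le k}|\partial^\nu u(y)|$.

\begin{theorem}\label{t1}
Let $P$ be any hyperbolic operator with constant coefficients, and $L$ a local
component at any point $y^0\in W$. If $L$ is not a holomorphic local lacuna,
then for every $R>0$ there are $k$ and $c>0$ such that
$$|E(P)|_k(y)\ge c\,|y-y^0|^{-R}$$
for all $y\in L$ close to $y^0$. In particular, the notions of a local
$C^\infty$-lacuna and a holomorphic local lacuna coincide.
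\end{theorem}

Let $A\subset\CP^{N-1}$ be the hypersurface $a(\xi)=0$, and let $Y$, $Y^0$ be
the hyperplanes $y\cdot\xi=0$, $y^0\cdot\xi=0$. For $y\in K\setminus W$, a class
$\alpha(y)\in H_{N-1}(\CP^{N-1}\setminus A,\,Y\setminus A;\C)$ depending
continuously on $y$ is constructed in \cite{ABG1}. Its boundary
$\beta(y)\in H_{N-2}(Y\setminus A;\C)$ is the (global) Petrovskii class. Outside
$K\cup(-K)$ both classes are zero. Any compact cycle in $Y^0\setminus A$ defines
a class in $H_{N-2}(Y\setminus A;\C)$ for all $y$ close to $y^0\ne0$: we move it
by a linear transformation which is close to the identity and takes $Y^0$ to
$Y$. The {\em local Petrovskii condition} of \cite{ABG2} requires that the
classes $\beta(y)$, for $y\in L$ close to $y^0$, arise in this way from a cycle
in $Y^0\setminus A$.

\begin{theorem}\label{t2}
Let $a$ be any homogeneous hyperbolic polynomial in $N\ge3$ variables, and $L$ a
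local component at any point $y^0\in W\setminus0$. The following conditions are
equivalent:

1$)$ $L$ satisfies the local Petrovskii condition;

2$)$ $L$ is a holomorphic local lacuna of all powers $a^k$, $k\ge1$;

3$)$ $L$ is a local $C^\infty$-lacuna of $a^k$ for at least one $k\ge N-2$.
\end{theorem}

Thus the conjecture of Atiyah, Bott and G\aa rding holds without exceptions,
and in its $C^\infty$ form, once $a$ is replaced by $a^{N-2}$. At points of
finite type no powers are needed, even if the coefficients are variable.

\subsection{Variable coefficients and generating families}\label{paired}

Consider the distributions
$$
\sigma_k^\pm(t)=\begin{cases}
(t+i0)^{-k}\pm(t-i0)^{-k}, & k\ge1,\\
t^{-k}\big(\log(t+i0)\pm\log(t-i0)\big), & k\le0.
\end{cases}
$$

\begin{definition}[cf. \cite{Gar}]\label{dp} \rm
A distribution $E$ defined close to $0\in\R^N$ is a {\em paired integral of
finite type} if
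\begin{equation}\label{pi}
E(y)\sim\sum_s\sum_{j\ge0}\int_{\R^n}
\sigma_{r-j}^{\pm}\big(F_s(x,y)\big)\,b_{s,j}(x,y)\,dx .
\end{equation}
This means that, in a fixed neighborhood of $0$, the remainders of the series
become arbitrarily smooth. Here $r\in\Z$, $n\ge2$, the index $s$ takes finitely
many values, and the sign $\pm$ depends only on $s$. The {\em generating
families} $F_s$ are real $C^\infty$ functions. The amplitudes $b_{s,j}$ are
$C^\infty$ and vanish for $x$ outside a fixed small neighborhood of $0$. It is
required that

a) each function $f_s=F_s(\cdot,0)$ has at $0$ a critical point with zero value
and finite Milnor number;

b) for each $s$ the differentials of
$F_s,\partial_{x_1}F_s,\dots,\partial_{x_n}F_s$ are independent at $(0,0)$, and
the covectors $d_yF_s(0,0)$ are pairwise non-proportional;

c) $b_{s,0}(0,0)\ne0$ for all $s$.

The {\em front} $W$ of $E$ is the set of those $y$ for which some $F_s(\cdot,y)$
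has a real critical point with zero value close to $0$.
\end{definition}

By \cite{DH}, \cite{Gar}, \cite{Gar2}, the fundamental solution of a strictly
hyperbolic operator of order $m$ with $C^\infty$ coefficients has this form at
any point of finite type of its front, that is, at a point where finitely many
rays from the source arrive and a) holds. In this case $n\equiv N \bmod 2$, and
$n/2-r$ is the number $\gamma$ from (\ref{gamma}). For a general paired integral
we set $\gamma=n/2-r$. The assumption $n\ge2$ is harmless, since one can add two
squares of new variables to $F_s$ and increase $r$ by $1$.

Each $F_s$ is induced by a smooth map $y\mapsto\lambda_s(y)$ from a polynomial
miniversal deformation of the hypersurface $f_s=0$. We say that $E$ is {\em
versal} at $0$ if these maps together form a submersion. A component $L$ of the
complement of $W$ {\em satisfies the Petrovskii condition} if, for each $s$, the
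set $\lambda_s(L)$ lies in an even (for the sign $-$) or odd (for the sign $+$)
local lacuna of this deformation in the sense of \cite{V16}. These notions are
recalled in \S\ref{periods}. In the case of constant coefficients this is the
form given to the local Petrovskii condition in \cite{V86}.

\begin{theorem}\label{t3}
Let $E$ be a paired integral of finite type. There are $k$ and $c>0$ such that
for any sufficiently small neighborhood $\Omega$ of $0$ and any component $L$ of
$\Omega\setminus W$ the following holds.

1$)$ If $L$ satisfies the Petrovskii condition, then $E|_L$ extends to a
$C^\infty$ function in $\Omega$.

2$)$ Otherwise $|E|_k(y)\ge c/|y|$ for all $y\in L$.
\end{theorem}

The number $k$ given by the proof depends on the singularity. At versal points,
however complicated, diffusion can be detected by the same derivatives as at the
non-singular ones.

\begin{theorem}\label{t4}
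Suppose in addition that $E$ is versal at $0$, and $0\in\overline L$. Then $L$
satisfies the Petrovskii condition if and only if all derivatives of $E$ of
orders at most $\max(1,\lceil\gamma\rceil)$ are bounded in $L$ close to $0$.
\end{theorem}

If $\gamma>0$, this order cannot be decreased. Indeed, at a non-singular point
with diffusion all derivatives of orders less than $\gamma$ are bounded.

\begin{corollary}
The lists of local lacunas at parabolic singularities given in \cite{V16} and
completed in \cite{V25} are also the complete lists of local
$C^\infty$-lacunas. All examples of diffusion in \cite{V20} are examples of
$C^\infty$-diffusion. \hfill $\Box$
\end{corollary}

\begin{remark} \rm
The implication 1)$\Rightarrow$2) of Theorem \ref{t2} is due to \cite{ABG2}, and
part 1) of Theorem \ref{t3} is essentially due to \cite{Gar}; we include short
proofs. The new statements are the converse ones. Several ideas in their proofs
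have predecessors. The qualitative part of Proposition \ref{dich} below is akin
to the comparison theorems for regular holonomic systems \cite{KK}, \cite{KS}.
Grothendieck's theorem is applied in \S\ref{necess} after the pattern of the
global theory \cite{ABG2}, and the variation operator in \S\ref{periods} as in
\cite{V86}. In \S\ref{hodge} we use Hodge symmetry to bound the exponents of
periods, which for a single function goes back to A.N.~Varchenko \cite{Var}. For
odd weights a statement close to Lemma \ref{hl} underlies the construction of
N\'eron models by C.~Schnell \cite{Sn2}.
\end{remark}

The common analytic tool of all proofs is described in \S\ref{nilsson}. Theorems
\ref{t1} and \ref{t2} are proved in \S\ref{lower} and \S\ref{necess}. After the
preparations of \S\ref{periods}, Theorems \ref{t3} and \ref{t4} are proved in
\S\ref{variable} and \S\ref{hodge}. The sign $\lesssim$ denotes an inequality up
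to a constant factor, valid close to the point under consideration.

\section{Functions of Nilsson type at a boundary point}\label{nilsson}

Let $L$ be a local component at $0\in\R^l$ of the complement of a closed
semialgebraic set of positive codimension, and $Q\ne0$ a real polynomial
vanishing on this set. By Hironaka's theorem there is a proper map $\pi$ of a
smooth variety onto $\C^l$, defined over $\R$, which is an isomorphism over
$\{Q\ne0\}$ and has the following property. Any real point of $\pi^{-1}(0)$ is
the center of a polydisc with real coordinates $z_1,\dots,z_l$, in which
$Q\circ\pi$ is a monomial times an invertible function. The hyperplanes $z_i=0$
cut the real part of a small such polydisc into open orthants. The image of each
orthant either lies in $L$ or does not meet $L$. We consider only the orthants
of the first kind. Changing signs, we write any of them as $\{0<z_i<\rho\}$,
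$\rho<1$.

\begin{definition} \rm
An analytic function or vector function $u$ in $L$ is {\em of Nilsson type} if,
for some $Q$ and $\pi$, in each of these orthants the function $u\circ\pi$ is a
finite sum
\begin{equation}\label{nil}
\sum_{\omega,\kappa}z^\omega(\log z)^\kappa\,h_{\omega,\kappa}(z),
\qquad \omega\in\C^l,\quad \kappa\in\Z_{\ge0}^l,
\end{equation}
with $h_{\omega,\kappa}$ holomorphic in the polydisc.
\end{definition}

We always assume that the exponents $\omega$ are distinct modulo $\Z^l$. The
Jacobian of $\pi$ is a monomial times an invertible function. Therefore all
functions $(\partial^\nu u)\circ\pi$ also have the form (\ref{nil}), in the same
polydisc.

\subsection{Main example}\label{example}

Integrals of rational forms over absolute or relative cycles in the fibers of an
algebraic family are of Nilsson type. Indeed, choose $Q$ so that the family is
topologically locally trivial over $\{Q\ne0\}$. The fundamental group of the
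punctured polydisc $\{0<|z_i|<\rho\}$ is abelian. Hence a flat section of the
homology bundle over it is a finite sum
$\sum z^\omega(\log z)^\kappa e_{\omega,\kappa}(z)$, where $e_{\omega,\kappa}$
are single-valued holomorphic sections. The integrals of a rational form over
$e_{\omega,\kappa}(z)$ are holomorphic in the punctured polydisc. By the
regularity theorem \cite{Nil}, \cite{Ler}, \cite{Del} they have at most poles on
the hyperplanes $z_i=0$, and the poles can be absorbed in $z^\omega$.

\subsection{The alternative}

\begin{proposition}\label{dich}
Let $u$ be a vector function of Nilsson type in $L$ which has no holomorphic
extension to a neighborhood of $0$. Then for every $R>0$ there is $k$ such that
$$
(1+|u(y)|)\,|y|^{-R}\lesssim|u|_k(y),\qquad y\in L .
$$
\end{proposition}

Expand a function $v$ of the form (\ref{nil}) as a series
$\sum_\delta z^\delta p_\delta(\log z)$, where the $p_\delta$ are polynomials.
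Call an index $i$ {\em singular} for $v$ if this series has a non-zero term in
which either $\delta_i\notin\Z_{\ge0}$ or $p_\delta$ depends on $\log z_i$.

\begin{lemma}\label{extract}
Let $i$ be singular for a scalar function $v$. Then there is a smaller polydisc
in which, for every $R'$, some differential operator $\mathcal D$ with bounded
holomorphic coefficients satisfies $|\mathcal Dv|\ge z_i^{-R'}$ in the orthant.
\end{lemma}

{\it Proof.} First we extract from $v$ any given term
$w=z^\delta p_\delta(\log z)$. Let $\mathcal N$ be the free $\C\{z\}$-module
spanned by the functions $z^\omega(\log z)^\kappa$, with $\omega$ as in
(\ref{nil}) and $|\kappa|$ not exceeding its maximal value there. Let
$\mathfrak m\subset\C\{z\}$ be the maximal ideal. The commuting operators
$\vartheta_j=z_j\partial/\partial z_j$ act in the finite-dimensional spaces
$\mathcal N/\mathfrak m^e\mathcal N$. The projection to their joint generalized
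eigenspace with eigenvalue $\delta$ is a polynomial in these operators. Hence
$w\in\mathcal N_v+\mathfrak m^e\mathcal N$ for all $e$, where $\mathcal N_v$ is
the submodule generated by all $\vartheta^\nu v$. By Krull's theorem
$w\in\mathcal N_v$. So, in a smaller polydisc, $w$ is obtained from $v$ by a
differential operator. All further operators will have polynomial coefficients.

Take a term $w$ which makes $i$ singular. If $\delta_i\in\Z_{\ge0}$, apply
$\partial_{z_i}^{\delta_i+1}$ to it. The exponent of $z_i$ becomes $-1$, and
$p_\delta$ is replaced by $\nabla(\nabla+1)\cdots(\nabla+\delta_i)p_\delta\ne0$,
where $\nabla=\partial/\partial\log z_i$. Thus we can assume that
$\delta_i\notin\Z_{\ge0}$. The operators $\vartheta_j-\delta_j$ differentiate
the polynomial $p_\delta$, and by means of them we obtain $z^\delta$. Now
differentiate in each $z_j$ exactly $\delta_j$ times if $\delta_j\in\Z_{\ge0}$,
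and sufficiently many times otherwise. The result is a non-zero multiple of
$z^{\delta'}$, where $\operatorname{Re}\delta'_j\le0$ for all $j$ and
$\operatorname{Re}\delta'_i\le-R'$. \hfill $\Box$
\medskip

{\it Proof of Proposition \ref{dich}.} Fix an orthant. Let $J$ be the set of
indices which are singular for at least one component of at least one of the
functions $(\partial^\nu u)\circ\pi$.

Suppose that the closure of the orthant in the polydisc contains a point $z^0$
such that $\pi(z^0)=0$ and $z^0_i\ne0$ for all $i\in J$. Then all functions
$(\partial^\nu u)\circ\pi$ extend holomorphically to $z^0$. Let $u_\nu$ be their
values at this point, and consider the formal series
$\hat u=\sum u_\nu y^\nu/\nu!$. By the chain rule, $\hat u\circ\pi$ is the
Taylor series of $u\circ\pi$ at $z^0$, and so it converges. If the composition
of a formal series with a holomorphic map germ $(\C^l,z^0)\to(\C^l,0)$
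converges, and the Jacobian of the germ is not identically zero, then the series
itself converges \cite{Gab}, \cite{EH}. So $\hat u$ is a holomorphic function
which coincides with $u$ on an open subset of $L$ arbitrarily close to $0$.
Since $L$ is a local component, $\hat u$ is an extension of $u$. This
contradicts our assumption.

Thus $J\ne\emptyset$, and the function $\zeta=\min_{i\in J}z_i$ vanishes at all
zeros of $\pi$ in the closed orthant. By the \L ojasiewicz inequality, in a
smaller orthant $\zeta\lesssim|\pi(z)|^\epsilon$ for some $\epsilon>0$. By the
definition of $J$ we have $1+|u\circ\pi|\lesssim\zeta^{-R_0}$ for some $R_0$.
The $z$-derivatives of the functions $(\partial^\nu u)\circ\pi$ are combinations
of such functions with bounded coefficients. Therefore Lemma \ref{extract},
applied to all $i\in J$, gives $\zeta^{-R'}\lesssim|u|_k\circ\pi$ for any $R'$
and suitable $k$. Taking $R'=R_0+R/\epsilon$ we obtain the desired estimate in a
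smaller orthant.

Since $\pi$ is proper, the images of finitely many of these smaller orthants
cover $L\cap\{Q\ne0\}$ close to $0$. The estimate extends to $L\cap\{Q=0\}$ by
continuity. \hfill $\Box$

\section{Fundamental solutions are of Nilsson type}\label{lower}

Theorem \ref{t1} follows from Proposition \ref{dich} and the next statement.

\begin{proposition}\label{isnil}
For any hyperbolic $P$, the function $E(P)$ is of Nilsson type in any local
component $L$ at any point of $W$.
\end{proposition}

We can assume that $L\subset K$, as otherwise $E(P)=0$ in $L$. Recall the
Herglotz--Petrovskii--Leray formulas \cite[Theorem 7.16]{ABG1}. Let $T$ be a
homogeneous polynomial, $q=km-N-\deg T$, and let
$\Omega_N=\sum_j(-1)^{j-1}\xi_j\,
d\xi_1\wedge\dots\widehat{d\xi_j}\dots\wedge d\xi_N$. Then in $K\setminus W$
\begin{equation}\label{hpl}
T(D)E(a^k)(y)=\begin{cases}
\displaystyle c_N\int_{\alpha(y)}\frac{(i\,y\cdot\xi)^q}{q!}\,
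\frac{T}{a^k}\,\Omega_N, & q\ge0,\\[10pt]
\displaystyle c_{N,q}\int_{{\rm tube}\,\beta(y)}(y\cdot\xi)^q\,
\frac{T}{a^k}\,\Omega_N, & q<0.
\end{cases}
\end{equation}
Here the constants are non-zero, and the Leray tube is taken around $Y$. For
homogeneous $P$ the proposition now follows from \S\ref{example}. In general
$E(P)$ is an infinite sum of such integrals, and we have to exclude the
appearance of essential singularities in this sum.

\subsection{Expansion in homogeneous terms}

Write $P=a+P_{m-1}+\dots+P_0$. By Svensson's theorem (\cite{Sve}, see also
\cite[\S12.4]{Hor}), the ratios $P_j/a$ are bounded on $\R^N-i\theta$. So is
$1/a$. Define homogeneous rational functions $R_j$ of degrees $-m-j$ by
$$
R_0=\frac1a,\qquad R_j=-\sum_{1\le e\le\min(j,m)}\frac{P_{m-e}}{a}\,R_{j-e}.
$$
This recursion gives estimates of the form $|R_j|\le C^{j+1}$, both on
$\R^N-i\theta$ and on any compact subset of $\{a\ne0\}\subset\C^N$. By
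homogeneity, the series $\sum R_j$ converges to $1/P$ uniformly on
$\R^N-it\theta$ for large $t$. Hence $E(P)=\sum E_j$ in the sense of
distributions, where $E_j$ is the inverse Fourier--Laplace transform of $R_j$.
Moreover, for test functions $\psi$ supported in a fixed ball,
\begin{equation}\label{order}
|\langle E_j,\psi\rangle|\le C_j\,\|\psi\|_{C^{N+1}} .
\end{equation}

Each $E_j$ is given by (\ref{hpl}) with $T/a^k=R_j$ and $q=m+j-N$. Choose $Q$ so
that the triples $(\CP^{N-1},A,Y)$ form a locally trivial bundle over
$\{Q\ne0\}$, and fix an orthant. The finitely many terms with $q<0$ have the
form (\ref{nil}). All other terms are integrals over one and the same cycle
$\alpha(y)$. By \S\ref{example} they have expansions
$$
E_j\circ\pi=\sum_{\omega,\kappa}z^\omega(\log z)^\kappa\,h_{j,\omega,\kappa}(z)
$$
with meromorphic coefficients and with a set of pairs $(\omega,\kappa)$
independent of $j$.

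Locally over the punctured polydisc, any flat family of relative homology
classes is represented by chains of bounded volume in a compact subset of
$\CP^{N-1}\setminus A$. The integrands are bounded there by $C^{j+1}/q!$. Hence
the series $\sum_jh_{j,\omega,\kappa}$ converge locally uniformly in the
punctured polydisc, and so do their Laurent coefficients. Proposition
\ref{isnil} is thereby reduced to the following lemma.

\subsection{A uniform bound on the poles}

\begin{lemma}
The orders of the poles of the functions $h_{j,\omega,\kappa}$ are bounded by a
number independent of $j$.
\end{lemma}

{\it Proof.} Consider, say, the hyperplane $z_1=0$, and write $z=(z_1,z')$. Take
test functions $\psi_1$ on the interval $(1,2)$ and $\psi_2$ on the open orthant
of the variables $z'$. Let $\psi_\epsilon(y)\,dy$ be the image under $\pi$ of
the density $\epsilon^{-1}\psi_1(z_1/\epsilon)\psi_2(z')\,dz$. The Jacobian of
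$\pi$ is a monomial times an invertible function. Therefore
$\|\psi_\epsilon\|_{C^{N+1}}=O(\epsilon^{-M})$, where $M$ depends only on $\pi$
and the chart. By (\ref{order}),
\begin{equation}\label{test}
\int (E_j\circ\pi)(\epsilon z_1,z')\,\psi_1(z_1)\psi_2(z')\,dz=O(\epsilon^{-M}),
\qquad\epsilon\to+0 .
\end{equation}
Expand $E_j\circ\pi$ as $\sum z_1^{\delta}(\log z_1)^e g_{\delta,e}(z')$. Among
the non-zero terms with the least $\operatorname{Re}\delta$ choose one with the
greatest $e$. In the left-hand side of (\ref{test}) the coefficient of
$\epsilon^\delta(\log\epsilon)^e$ equals
$\int z_1^\delta\psi_1\,dz_1\int g_{\delta,e}\psi_2\,dz'$, which is non-zero for
suitable $\psi_1,\psi_2$. Hence $\operatorname{Re}\delta\ge-M$. \hfill $\Box$

\section{Necessity of the local Petrovskii condition}\label{necess}

Here we prove Theorem \ref{t2}. We use the following remark: if all derivatives
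of some order of a function in $L$ extend holomorphically to $y^0$, then so does
the function. Indeed, the extensions are compatible and can be integrated in a
ball, whose intersection with $L$ is connected.

If condition 1) holds, then the tube in (\ref{hpl}) can be chosen the same for
all $y\in L$ close to $y^0$. So all high derivatives of $E(a^k)$ extend
holomorphically, which gives 2). Obviously 2) implies 3).

\subsection{From one power to all powers}

Assume 3). By Theorem \ref{t1}, $E(a^k)$ extends holomorphically from $L$ to
$y^0$. Let $\mathcal W$ be the algebra of differential operators in $\xi$ with
polynomial coefficients. Close to any point $\xi\ne0$, the polynomial $a$ is the
product of an invertible function and a function of $N-1\ge2$ variables. The
roots of the Bernstein--Sato polynomial of such a function lie in the open
interval $(-(N-1),0)$, see \cite[Theorem 0.4]{Sa3}. Therefore, for $j\ge N-2$,
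the function $a^{-j-1}$ is obtained close to this point from $a^{-j}$ by a
differential operator. It follows that the module
$\C[\xi,a^{-1}]/\mathcal Wa^{-k}$ is supported at the origin. That is, for any
$j$ we have $\xi^\nu a^{-j}\in\mathcal Wa^{-k}$ if $|\nu|$ is large.

By the Fourier--Laplace transform, all high derivatives of $E(a^j)$ are obtained
from $E(a^k)$ by differential operators with polynomial coefficients. This
proves 2).

\subsection{Construction of the limit cycle}

Assume 2). Choose linear coordinates so that $y^0=(1,0,\dots,0)$, and put
$y=(y_1,y')$, $\xi=(\xi_1,\xi')$, $\lambda=y'/y_1$. The coordinates $\xi'$
identify $Y\setminus A$ with
$$
X_\lambda=\CP^{N-2}\setminus\{a_\lambda=0\},\qquad
a_\lambda(\xi')=a(-\lambda\cdot\xi',\xi').
$$
This is a smooth affine variety (empty if $a_\lambda\equiv0$). Its regular forms
of top degree are the forms $T\,\Omega_{N-1}/a_\lambda^k$, where $T(\xi')$ is
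homogeneous of degree $km-N+1$. Let $I_{T,k}(y)$ be the integral of such a form
over $\beta(y)$. By (\ref{hpl}) with $q=-1$ and the residue formula, $I_{T,k}$
is a constant multiple of $y_1\,T(D)E(a^k)$. Hence it extends holomorphically
from $L$ to $y^0$. Put
$$
\ell\big(T\,\Omega_{N-1}/a_0^k\big)=I_{T,k}(y^0).
$$
The identities $I_{a_\lambda T,\,k+1}(y)=I_{T,k}(y)$ pass to the limit
$y\to y^0$, so $\ell$ is a well-defined linear functional on the regular top
forms of $X_0$. (If $a_0\equiv0$, they show that all $I_{T,k}(y^0)$ vanish.) Any
exact regular form $d(\eta/a_0^k)$ on $X_0$ is included in the family of exact
forms $d(\eta/a_\lambda^k)$, whose numerators are polynomial in $\lambda$.
Therefore $\ell$ vanishes on exact forms. By Grothendieck's theorem \cite{Gro},
the cohomology of a smooth affine variety is computed by its regular forms.
Hence $\ell$ is the integration over some compact cycle $\beta^0$ in $X_0$.

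This cycle lies in $X_\lambda$ for all $\lambda$ from some ball centered at $0$.
Let $I'_{T,k}(y)$ be the integrals of our forms over $\beta(y)-\beta^0$. They
extend holomorphically to $y^0$, and all of them vanish there. Differentiating
under the integral sign, we see that any first derivative of $I'_{T,k}$ is a
combination of the functions $I'_{T',k+1}$ with coefficients holomorphic at
$y^0$. By induction, all derivatives of all $I'_{T,k}$ vanish at $y^0$. These
functions are analytic in the intersection of $L$ with a fixed ball around
$y^0$, and this intersection is connected. So they vanish in it identically.
Applying Grothendieck's theorem to $X_\lambda$, we see that $\beta(y)$ is
homologous to $\beta^0$. This is condition 1). \hfill $\Box$

\section{Local Petrovskii classes and periods of projective hypersurfaces}
\label{periods}

\subsection{Normal form and Petrovskii classes}\label{nf}

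Let $f$ be a real function germ in $n\ge2$ variables having at $0$ a critical
point with zero value and finite Milnor number. By finite determinacy we can
assume that $f$ is a polynomial, and can add to it a generic real form of a
large degree $d$. After that, $0$ is the only singular point of the closure of
$\{f=0\}$ in $\CP^n$. Let $\varphi_1=1,\varphi_2,\dots,\varphi_l$ be a monomial
basis of the algebra $\cA(f)=\C\{x\}/(f,\partial_1f,\dots,\partial_nf)$. As $d$
is large, $\deg\varphi_i\le d-n-1$. The family
$$
G(x,\lambda)=f(x)+\lambda_1\varphi_1(x)+\dots+\lambda_l\varphi_l(x)
$$
is a miniversal deformation of the hypersurface $f=0$. In particular, any smooth
deformation $F(x,y)$ of $f$ takes the form $G(x,\lambda(y))$, $\lambda(0)=0$,
after a smooth change of the variables $x$ depending on $y$ and a multiplication
by a positive function, see \cite{AVG}.

Let $B\subset\C^n$ be a Milnor ball of $f$. Let $\overline V_\lambda$ be the
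closure of $\{G(\cdot,\lambda)=0\}$ in $\CP^n$, and
$V_\lambda=\overline V_\lambda\cap B$. We keep $\lambda$ in a complex ball
$\mathcal B$ so small that $\overline V_\lambda$ is smooth outside the interior
of $B$ and transversal to $\partial B$. Homology is taken with rational
coefficients. By a theorem of J.~Scherk \cite{Sch}, for large $d$ and
non-singular $V_\lambda$ the restriction
$H^{n-1}(\overline V_\lambda)\to H^{n-1}(V_\lambda)$ is surjective.
Equivalently, in the sequence
\begin{equation}\label{scherk}
H_{n-1}(V_\lambda)\longrightarrow H_{n-1}(\overline V_\lambda)
\longrightarrow H_{n-1}(V_\lambda,\partial V_\lambda)
\end{equation}
the first map is injective and the second one is surjective.

Let $\Lambda\subset\mathcal B\cap\R^l$ be a local component at $0$ of the set of
those $\lambda$ for which $V_\lambda$ has no real singular points. For
$\lambda\in\Lambda$, move $\R^n$ off $V_\lambda$ by the maps
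$x\mapsto x\pm i\epsilon v(x,\lambda)$. Here $\epsilon$ is small, and $v$ is a
convex combination of $\operatorname{grad}_xG$ and $\operatorname{grad}f$, equal
to the former close to $0$ and to the latter outside a ball $B'$ smaller than
$B$. Denote by $\Pi_\pm(\lambda)$ the parts of the resulting chains in $B$. Fix
the sign $\pm$ in $\sigma_k=\sigma_k^\pm$, and with the same sign put
$$\Pi(\lambda)=\Pi_+(\lambda)\pm\Pi_-(\lambda).$$
The boundary $\partial\Pi\subset\partial B$ does not depend on $\lambda$.

If $V_\lambda$ is non-singular, the tube map
$H_{n-1}(V_\lambda,\partial V_\lambda)\to
H_n(B\setminus V_\lambda,\partial B\setminus V_\lambda)$ is an isomorphism. The
preimage $\mathcal P(\lambda)$ of the class of $\Pi(\lambda)$ is the {\em odd}
(for the sign $+$) or {\em even} (for the sign $-$) {\em local Petrovskii
class}. The even class is represented by the set of real points of $V_\lambda$.
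The component $\Lambda$ is a {\em local lacuna} of the corresponding parity if
$\mathcal P(\lambda)=0$. It will be seen from the proof of Proposition
\ref{per} that it suffices to check this at one point.

\subsection{Real integrals and periods}

For a polynomial $\varphi$ and $\lambda\in\Lambda$ put
$$
K_k[\varphi](\lambda)=\int_{\Pi(\lambda)}\varphi\,G^{-k}\,dx .
$$
If $k\le0$, we insert in the integrand the factor $\log G$, continued to
$\Pi_\pm$ from $\log(G\pm i0)$. Let $\chi$ be a smooth function on $\R^n$, equal
to $1$ in a neighborhood of $B'\cap\R^n$ and supported inside $B$.

\begin{lemma}\label{cutoff}
The difference $K_k[\varphi]-\int_{\R^n}\sigma_k(G)\,\varphi\chi\,dx$ extends
from $\Lambda$ to a smooth function in $\mathcal B\cap\R^l$.
\end{lemma}

{\it Proof.} Inserting the factor $\chi(\operatorname{Re}x)$ in the integrand of
$K_k[\varphi]$ changes this function by an integral over a fixed chain, which is
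analytic in $\lambda$. By the Stokes formula, the remaining difference consists
of integrals over the sets
$\{x\pm i\tau v:\ x\in\operatorname{supp}d\chi,\ 0\le\tau\le\epsilon\}$. Close
to the zeros of $G$ in these sets we have $\pm\operatorname{Im}G\ge0$ and
$d_xG\ne0$. Integrating by parts in $x$, we replace the singular factor of the
integrand by $G^M\log G$ with arbitrarily large $M$. \hfill $\Box$
\medskip

Now we complete $\Pi(\lambda)$ to an absolute cycle. Choose $\lambda^*\in\Lambda$
with non-singular $V_{\lambda^*}$. By (\ref{scherk}), $\mathcal P(\lambda^*)$ is
the part in $B$ of a cycle in $\overline V_{\lambda^*}$. The tube over this
cycle shows that $-\partial\Pi$ bounds a chain $C'$ in the complement of
$\overline V_{\lambda^*}$ and of the interior of $B$. If
$\mathcal P(\lambda^*)=0$, we choose $C'$ in $\partial B$ and such that
$\Pi(\lambda^*)+C'$ bounds in $B\setminus V_{\lambda^*}$. Outside the interior
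of $B$ our family of hypersurfaces is trivial over $\mathcal B$. Hence $C'$ can
be included in a continuous family of chains $C'(\lambda)$,
$\lambda\in\mathcal B$, which avoid $\overline V_\lambda$, have the same
boundary, and lie in $\partial B$ if $C'$ does. Put
$C(\lambda)=\Pi(\lambda)+C'(\lambda)$ for $\lambda\in\Lambda$.

For $k\ge1$ let $U_k(\lambda)$ be the vector of all integrals
$$
\int_{C(\lambda)}\frac{x^\nu\,dx}{G^k},\qquad|\nu|\le kd-n-1,
$$
and put $U_k=0$ for $k\le0$. The integrands are regular in
$\CP^n\setminus\overline V_\lambda$. By \S\ref{example}, $U_k$ is of Nilsson
type in $\Lambda$. Its components differ from $K_k[x^\nu]$ by functions
holomorphic in $\mathcal B$. These components and their first derivatives are
combinations of the components of $U_{k+1}$ with polynomial coefficients. In
particular,
\begin{equation}\label{der}
|U_k|_j\lesssim|U_{k+j}| .
\end{equation}

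\begin{proposition}\label{per}
1$)$ If $\Lambda$ is a local lacuna, then all $U_k$ are zero, and all functions
$K_k[\varphi]$, $k\in\Z$, extend holomorphically to $\mathcal B$.

2$)$ Otherwise $U_n$ has no holomorphic extension to a neighborhood of $0$.
\end{proposition}

{\it Proof.} Recall from \cite{Gri} that for non-singular $\overline V_\lambda$
the forms defining $U_n$ span $H^n(\CP^n\setminus\overline V_\lambda;\C)$. Also,
the tube map identifies the primitive part of $H_{n-1}(\overline V_\lambda)$
with $H_n(\CP^n\setminus\overline V_\lambda)$.

1) Suppose that $\mathcal P(\lambda^*)=0$. For $k\ge1$ and any $\varphi$, the
integral of $\varphi G^{-k}dx$ over $C(\lambda)$ vanishes for $\lambda$ close to
$\lambda^*$, and hence in all of $\Lambda$. So $U_k=0$. (In particular, the
classes of $C(\lambda)$ and $\mathcal P(\lambda)$ vanish for all
$\lambda\in\Lambda$ with non-singular $V_\lambda$.) Moreover, $-K_k[\varphi]$ is
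the integral over $C'(\lambda)$, which is holomorphic in $\mathcal B$. For
$k\le0$ we use descending induction: the derivative
$\partial K_k[\varphi]/\partial\lambda_i$ is a multiple of
$K_{k+1}[\varphi\varphi_i]$ plus a polynomial.

2) Suppose that $U_n$ is holomorphic at $0$. Then the class of $C(\lambda)$ is
invariant under the monodromy along all loops in the complement of the complex
discriminant in a small ball. Write this class as the tube over a primitive
class $\Gamma$. The image of $\Gamma$ in $H_{n-1}(V_\lambda,\partial V_\lambda)$
is $\mathcal P(\lambda)$. Transport all these classes to a point
$(\lambda_1,0,\dots,0)$, and let $\lambda_1$ go around $0$. Then $\Gamma$
changes by the image of the class
$\operatorname{Var}\mathcal P\in H_{n-1}(V_\lambda)$, where $\operatorname{Var}$
is the variation operator of $f$. By (\ref{scherk}) we get
$\operatorname{Var}\mathcal P=0$. The variation operator of an isolated
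singularity is an isomorphism \cite{AVG}, hence $\mathcal P=0$. \hfill $\Box$

\section{Paired integrals with smooth phases and amplitudes}\label{variable}

In this section we prove Theorem \ref{t3}. The multiplication of $F_s$ by a
positive function only changes the amplitudes in (\ref{pi}), up to smooth
summands. So we can assume that $F_s=G_s(x,\lambda_s(y))$ as in \S\ref{nf}. For
a smooth function $g(x,y)$ put
$$
I_k^s[g](y)=\int_{\R^n}\sigma_k(F_s)\,g\,\chi\,dx .
$$
Modulo functions smooth close to $y=0$, this integral depends only on the germ
of $g$ at $(0,0)$. It is bounded for $k\le0$, since $\log|G_s|$ is integrable
uniformly in $\lambda$ (by the Weierstrass preparation theorem). For $k<0$ it is
of class $C^{-k-1}$.

Modulo polynomials we have $\sigma_k'=c_k\sigma_{k+1}$, where $c_k\ne0$ does not
depend on the sign $\pm$. Omitting the index $s$, we obtain the following
congruences modulo smooth functions:
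\begin{gather}
\partial_{y_i}I_k[g]\equiv c_kI_{k+1}[g\,\partial_{y_i}F]+I_k[\partial_{y_i}g],
\label{r1}\\
c_{k-1}I_k[g\,\partial_{x_j}F]\equiv-I_{k-1}[\partial_{x_j}g],\qquad
I_k[gF]\equiv\begin{cases}I_{k-1}[g],&k\ne1,\\ 0,&k=1.\end{cases}\label{r2}
\end{gather}
By Malgrange's preparation theorem \cite{Mal}, any $g$ can be written as
$$
g=\sum_ih_i(y)\varphi_i+e_0F+\sum_je_j\,\partial_{x_j}F
$$
with smooth $h_i(y)$ and $e_j(x,y)$. This can be done in a neighborhood
independent of $g$. Indeed, for every small $y$ the monomials $\varphi_i$ span
the sum of the algebras $\cA$ of all singular points of $F(\cdot,y)=0$ in $B$.
So the preparation theorem applies at every such $y$, and the local
decompositions can be glued by partitions of unity in $x$ and in $y$. By
(\ref{r2}), for some smooth $g'$ we have
\begin{equation}\label{red}
I_k[g]\equiv\sum_ih_i(y)\,I_k[\varphi_i]+I_{k-1}[g'] .
\end{equation}

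\subsection{Sufficiency}

Let $L$ satisfy the Petrovskii condition. By Lemma \ref{cutoff} and Proposition
\ref{per}, all functions $I_k^s[\varphi_i]$ extend smoothly from $L$ to
$\Omega$. Apply (\ref{red}) repeatedly to a long partial sum of (\ref{pi}). We
find that for every $M$ the function $E|_L$ is the restriction of a function of
class $C^M(\Omega)$. The jets of these extensions on
$\overline L\cap\Omega$ are determined by $E|_L$, so together they form a Whitney
jet of infinite order. Whitney's extension theorem gives part 1) of Theorem
\ref{t3}.

\subsection{Derivatives of $E$ control all periods}

For $y\notin W$ put
$$
S_k(y)=1+\sum_s\big|U_k^s(\lambda_s(y))\big| ,
$$
where $U_k^s$ is the period vector of $G_s$ in the component containing
$\lambda_s(y)$. There are only finitely many such components, so all constants
below can be chosen independent of them. By Lemma \ref{cutoff} and induction
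based on (\ref{red}), for any smooth $g$
\begin{equation}\label{upper}
|I_k^s[g]|\lesssim S_k .
\end{equation}
Put $q_0=1$ if $E$ is versal, and $q_0=\sum_s\dim\cA(f_s)$ otherwise.

\begin{lemma}\label{control}
If $q\ge q_0$, then $S_{r+q}\lesssim S_{r+q-1}+|E|_q$ outside $W$.
\end{lemma}

{\it Proof.} Let $\cA=\bigoplus_s\cA(f_s)$, and let $p_i\in\cA$ be the element
with components $\partial_{y_i}F_s(\cdot,0)$. We claim that the monomials
$p^\nu$, $|\nu|=q$, span $\cA$.

By Definition \ref{dp}\,b), after a linear change of $y$ the element $p_1$ is
invertible. In the versal case the $p_i$ themselves span $\cA$, and it remains
to multiply them by $p_1^{q-1}$. In the general case consider the ratios
$p_i/p_1$. Their values at $x=0$ separate the summands of $\cA$, because the
covectors $d_yF_s(0,0)$ are not proportional. The tangent space of $\cA(f_s)$ is
the kernel of the Hessian of $f_s$. A non-zero vector $v$ of this kernel
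annihilated by all $d(p_i/p_1)$ would give a relation
$\sum v_j\,d(\partial_{x_j}F_s)=c\,dF_s$ at $(0,0)$, which is impossible. Thus
the ratios generate the algebra $\cA$. The polynomials of degree at most $q$ in
them therefore span it, and multiplication by $p_1^q$ proves the claim.

The element of $\cA$ with components $b_{s,0}(\cdot,0)$ is invertible. By the
preparation theorem, any collection of germs $g_s(x,y)$ can therefore be written
as
$$
g_s=\sum_{|\nu|=q}h_\nu(y)\,b_{s,0}\,(\partial_yF_s)^\nu
+e_{s,0}F_s+\sum_je_{s,j}\,\partial_{x_j}F_s ,
$$
where the smooth functions $h_\nu$ do not depend on $s$. By (\ref{r1}) and
(\ref{upper}), for $|\nu|=q$ we have
$$
\partial^\nu E=c_r\cdots c_{r+q-1}\sum_s
I^s_{r+q}\big[b_{s,0}(\partial_yF_s)^\nu\big]+O(S_{r+q-1}).
$$
Together with (\ref{r2}) and (\ref{upper}) this gives
$\big|\sum_sI^s_{r+q}[g_s]\big|\lesssim|E|_q+S_{r+q-1}$. Take a monomial in $x$
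for one of the $g_s$, and zero for all others. By Lemma \ref{cutoff} we obtain
the required bound for each component of each $U^s_{r+q}$. \hfill $\Box$

\subsection{Necessity}

Put $k_0=\max(n,r+q_0)$. If a component $\Lambda$ for $G_s$ is a local lacuna,
then $U^s_{k_0}=0$ in it. Otherwise, by Proposition \ref{per}, $U^s_n$ has no
holomorphic extension to $0$. Neither has $U^s_{k_0}$, through which $U^s_n$ is
expressed with polynomial coefficients. By Proposition \ref{dich} and
(\ref{der}), there is $k_1>k_0$ such that
$$
(1+|U^s_{k_0}(\lambda)|)/|\lambda|\lesssim|U^s_{k_1}(\lambda)|
$$
in all components which are not local lacunas. We have
$|\lambda_s(y)|\lesssim|y|$. So, wherever the Petrovskii condition fails,
$$
S_{k_0}(y)/|y|\ \lesssim\ S_{k_1}(y)\ \lesssim\ S_{k_0}(y)+|E|_{k_1-r}(y),
$$
the second inequality being obtained by iterating Lemma \ref{control}. For small
$|y|$ the term $S_{k_0}$ on the right is absorbed by the left-hand side. Since
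$S_{k_0}\ge1$, this proves part 2) of Theorem \ref{t3}. \hfill $\Box$

\section{The order of diffusion at versal points}\label{hodge}

Here we prove Theorem \ref{t4}. The point is that the cycle $C(\lambda)$ has
real coefficients, and therefore is controlled by one half of the Hodge
filtration.

\subsection{Bounded periods of a real cycle}

We use M.~Saito's theory of mixed Hodge modules \cite{Sa1}, \cite{Sa2}. We work
with left $D$-modules, and index the Hodge filtration $\cF^\bullet$ decreasingly,
so that it extends the usual filtration of a variation of Hodge structure. The
Kashiwara--Malgrange filtration $V^\bullet$ along a hypersurface $t=0$ is
normalized so that $t\partial_t-e$ is nilpotent on $\operatorname{Gr}^e_V$.

Let $H$ be a polarizable integral variation of Hodge structure of weight $w$ on
a Zariski open subset $X^0$ of a smooth algebraic variety $X$, and let $\cM$ be
its minimal extension to $X$. Let $Z$ be a smooth algebraic curve with a local
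parameter $\tau$ at a point $0\in Z$, and $g:Z\to X$ a morphism such that
$g(Z\setminus0)\subset X^0$. Let $\Gamma$ be a {\em real} flat section of the
dual of $g^*H$ over a small interval $0<\tau<\tau_0$. Put $p=\lceil w/2\rceil$.

\begin{lemma}\label{hl}
If $\langle\Gamma,g^*\eta\rangle$ is bounded as $\tau\to+0$ for all germs
$\eta\in\cF^p\cM$ at $g(0)$, then it is bounded for all germs $\eta\in\cM$.
\end{lemma}

{\it Proof.} Passing to a ramified covering of $Z$, we can assume that the
monodromy of $g^*H$ at $0$ is unipotent. Let $\sN$ be its logarithm, and $\cH$
Deligne's canonical extension. With the suitable sign convention for $\sN$, the
sections of $\cH$ have the form
$$
\eta(\tau)=\exp\Big(\frac{\log\tau}{2\pi i}\,\sN\Big)v(\tau),
$$
where $v$ is a holomorphic function with values in the space $H_\infty$ of
multivalued flat sections. By \cite{Schmid}, the Hodge bundles extend to
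subbundles $\cF^\bullet\cH$. The values $v(0)$ of their sections define a mixed
Hodge structure in $H_\infty$, and all weights of $H_\infty/\sN H_\infty$ are at
least $w$.
\smallskip

{\it Step 1: restriction to the curve.} The module
$\cM_Z=\mathcal O_Z\otimes_{\mathcal O_X}\cM$ underlies a mixed Hodge module
extending $g^*H$, such that $\cF^p\cM_Z$ is contained in the image of
$\mathcal O_Z\otimes\cF^p\cM$ (compare \cite{MP}). Indeed, factor $g$ through
its graph. For the projection $Z\times X\to X$ the filtration is just pulled
back. The embedding of the graph is locally a composition of embeddings of
smooth hypersurfaces $t=0$. For each of these, $\cM/t\cM$ is the cokernel of the
morphism of mixed Hodge modules
$$\operatorname{var}=t:\operatorname{Gr}_V^{-1}\cM\to\operatorname{Gr}_V^0\cM ,$$
see \cite[2.24]{Sa2}. Its Hodge filtration is the image of
$\cF^\bullet\cM\cap V^0\cM$, and so is contained in the image of
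$\cF^\bullet\cM$.

Let $j$ be the embedding $Z\setminus0\to Z$, and let $\cM'$ be the image of
$\cM_Z$ in the mixed Hodge module $j_*j^*\cM_Z=\cH[\tau^{-1}]$. In the latter
module $V^e=\tau^e\cH$ for $e\in\Z$, and the term $\cF^p$ contains
$\tau^{-1}\cF^p\cH$, see \cite[3.2]{Sa1}. Morphisms of mixed Hodge modules are
strict with respect to $\cF$. Therefore our assumption implies that
\begin{equation}\label{bdd}
\langle\Gamma,\eta\rangle\ \mbox{ is bounded for all }\
\eta\in\cM'\cap\tau^{-1}\cF^p\cH .
\end{equation}

The quotient $\cH[\tau^{-1}]/\cM'$ is supported at $0$, hence $\cM'\supset\cH$.
Let $H'\subset H_\infty$ be the space of values $v(0)$ of those sections
$\eta\in\cH$ for which $\eta/\tau\in\cM'$. It is the image of the morphism
$\operatorname{var}$ of $\cM'$, and so is a mixed Hodge substructure. It
contains $\sN H_\infty$, because $\partial_\tau\cH\subset\cM'$.
\smallskip

{\it Step 2: $\Gamma$ annihilates $H'$.} Take $v_0\in\cF^pH_\infty$ and a section
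$\eta\in\cF^p\cH$ with $v(0)=v_0$. Then
$$
\langle\Gamma,\eta(\tau)\rangle=\sum_{e\ge0}\frac1{e!}
\Big(\frac{\log\tau}{2\pi i}\Big)^e\langle\Gamma,\sN^ev_0\rangle+o(1).
$$
By (\ref{bdd}) this function is bounded, and it is $O(\tau)$ if $v_0\in H'$.
Thus $\Gamma$ annihilates $\cF^pH'$ and all spaces $\sN^e\cF^pH_\infty$, $e\ge1$.
Being real, it annihilates their complex conjugates too.

A mixed Hodge structure whose weights are at least $w$ is the sum of $\cF^p$ and
$\overline{\cF^p}$, since this is true for each graded piece of the weight
filtration. Applying this to $H_\infty/\sN H_\infty$ and iterating, we obtain
$$
H_\infty=\sum_{e\ge0}\sN^e\big(\cF^pH_\infty+\overline{\cF^pH_\infty}\big).
$$
Hence $\Gamma$ annihilates $\sN H_\infty$. Applying the same remark to the
substructure $H'/\sN H_\infty$, we obtain
$H'=\cF^pH'+\overline{\cF^pH'}+\sN H_\infty$. So $\Gamma$ annihilates $H'$.
\smallskip

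{\it Step 3.} By Step 2, for any $\eta\in\cH$ the function
$\langle\Gamma,\eta(\tau)\rangle=\langle\Gamma,v(\tau)\rangle$ is holomorphic at
$0$, and it vanishes at $0$ if $\eta/\tau\in\cM'$. Thus the pairing of $\Gamma$
with any section of $V^{-1}\cM'=\cM'\cap\tau^{-1}\cH$ is holomorphic. These
sections generate $\cM'$ under differentiation, because the maps
$\partial_\tau:\operatorname{Gr}^e_V\to\operatorname{Gr}^{e-1}_V$ are bijective
for $e\ne0$. Hence the pairing is holomorphic on all of $\cM'$. \hfill $\Box$

\begin{proposition}\label{half}
In the notation of \S\ref{periods}, suppose that $U_{\lceil n/2\rceil}$ is
bounded on a half-branch of a real algebraic curve which tends to $0$, lies in
$\Lambda$, and avoids the complex discriminant. Then $\Lambda$ is a local
lacuna.
\end{proposition}

{\it Proof.} Let $X$ be the space of all hypersurfaces of degree $d$ in $\CP^n$,
and $H$ the variation of their primitive cohomology, of weight $w=n-1$. By a
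theorem of Schnell \cite{Sn1}, for large $d$ the minimal extension $\cM$ of $H$
is described by residues: for each $k\ge1$ the sheaf $\cF^{n-k}\cM$ is locally
generated over $\mathcal O_X$ by the residue classes of the forms
$x^\nu dx/G^k$, $|\nu|\le kd-n-1$, where $G$ is the equation of the variable
hypersurface.

Let $Z$ be the normalization of our curve, and $\Gamma$ the primitive rational
class whose tube is $C(\lambda)$. We have $n-p=\lceil n/2\rceil$, so Lemma
\ref{hl} applies and shows that all $U_k$ are bounded on the half-branch. By
(\ref{der}), so are all derivatives of $U_n$. By Proposition \ref{dich}, $U_n$
extends holomorphically to $0$. It remains to use Proposition \ref{per}.
\hfill $\Box$

\subsection{Proof of Theorem \ref{t4}}

The part ``only if'' follows from Theorem \ref{t3}. Conversely, suppose that
$|E|_q$ is bounded in $L$ close to $0$, where $q=\max(1,\lceil\gamma\rceil)$. By
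versality, the components of all maps $\lambda_s$ can be included in a system of
local coordinates in $\R^N$. In these coordinates $L$ contains the product of a
ball and of some local components $\Lambda_s$. By the curve selection lemma, in
each $\Lambda_s$ there is a half-branch $\lambda_s(\tau)$, $0<\tau\le\tau_0$, of
an algebraic curve, which tends to $0$, is analytic at $\tau=0$, and avoids the
complex discriminant. Together they define a path $y(\tau)$ in $L$.

Since $q_0=1$, Lemma \ref{control} gives $S_{r+1}\lesssim S_r$ and
$S_{r+q}\lesssim S_r$ on this path. If $r\le0$, then $S_r=1$. If $r\ge1$, then
by (\ref{der})
$$
\Big|\frac{d}{d\tau}U^s_r(\lambda_s(\tau))\Big|\lesssim S_{r+1}(y(\tau))
\lesssim1+\sum_{s'}\big|U^{s'}_r(\lambda_{s'}(\tau))\big| ,
$$
and $S_r$ is bounded on the path by Gronwall's inequality. In both cases
$S_{r+q}$ is bounded on the path. Finally,
$r+q\ge r+\lceil n/2-r\rceil=\lceil n/2\rceil$. By Proposition \ref{half}, all
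$\Lambda_s$ are local lacunas. \hfill $\Box$

\begin{thebibliography}{99}

\bibitem{AVG} V.I.~Arnold, S.M.~Gusein-Zade, A.N.~Varchenko, {\it Singularities
of differentiable maps}, Vols. 1, 2, Birkh\"auser, 1985, 1988.

\bibitem{ABG1} M.F.~Atiyah, R.~Bott, L.~G\aa rding, Lacunas for hyperbolic
differential operators with constant coefficients. I, Acta Math. 124 (1970),
109--189.

\bibitem{ABG2} M.F.~Atiyah, R.~Bott, L.~G\aa rding, Lacunas for hyperbolic
differential operators with constant coefficients. II, Acta Math. 131 (1973),
145--206.

\bibitem{Bor} V.A.~Borovikov, Fundamental solutions of linear partial
differential equations with constant coefficients, Trudy Moskov. Mat. Obshch. 8
(1959), 199--257.

\bibitem{Dav} A.M.~Davydova, {\it A sufficient condition for the absence of a
lacuna for a partial differential equation of hyperbolic type}, Thesis, Moscow
State University, 1945.

\bibitem{Del} P.~Deligne, {\it \'Equations diff\'erentielles \`a points
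singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{DH} J.J.~Duistermaat, L.~H\"ormander, Fourier integral operators. II,
Acta Math. 128 (1972), 183--269.

\bibitem{EH} P.M.~Eakin, G.A.~Harris, When $\Phi(f)$ convergent implies $f$ is
convergent, Math. Ann. 229 (1977), 201--210.

\bibitem{Gab} A.M.~Gabrielov, Formal relations between analytic functions, Math.
USSR Izv. 7 (1973), 1056--1088.

\bibitem{Gar} L.~G\aa rding, Sharp fronts of paired oscillatory integrals, Publ.
RIMS 12, Suppl. (1977), 53--68.

\bibitem{Gar2} L.~G\aa rding, {\it Singularities in linear wave propagation},
Lecture Notes in Math. 1241, Springer, 1987.

\bibitem{Gri} P.A.~Griffiths, On the periods of certain rational integrals. I,
II, Ann. of Math. 90 (1969), 460--541.

\bibitem{Gro} A.~Grothendieck, On the de Rham cohomology of algebraic varieties,
Publ. Math. IH\'ES 29 (1966), 95--103.

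\bibitem{Hor} L.~H\"ormander, {\it The analysis of linear partial differential
operators. II}, Springer, 1983.

\bibitem{KK} M.~Kashiwara, T.~Kawai, On holonomic systems of microdifferential
equations. III, Publ. RIMS 17 (1981), 813--979.

\bibitem{KS} M.~Kashiwara, P.~Schapira, {\it Moderate and formal cohomology
associated with constructible sheaves}, M\'em. Soc. Math. France 64, 1996.

\bibitem{Ler} J.~Leray, Un compl\'ement au th\'eor\`eme de N.~Nilsson sur les
int\'egrales de formes diff\'erentielles \`a support singulier alg\'ebrique,
Bull. Soc. Math. France 95 (1967), 313--374.

\bibitem{Mal} B.~Malgrange, {\it Ideals of differentiable functions}, Oxford
Univ. Press, 1966.

\bibitem{MP} M.~Musta\c t\u a, M.~Popa, Restriction, subadditivity, and
semicontinuity theorems for Hodge ideals, Int. Math. Res. Not. (2018),
3587--3605.

\bibitem{Nil} N.~Nilsson, Some growth and ramification properties of certain
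integrals on algebraic manifolds, Ark. Mat. 5 (1965), 463--476.

\bibitem{Pet} I.G.~Petrovskii, On the diffusion of waves and the lacunas for
hyperbolic equations, Mat. Sb. 17 (1945), 289--370.

\bibitem{Sa1} M.~Saito, Modules de Hodge polarisables, Publ. RIMS 24 (1988),
849--995.

\bibitem{Sa2} M.~Saito, Mixed Hodge modules, Publ. RIMS 26 (1990), 221--333.

\bibitem{Sa3} M.~Saito, On microlocal $b$-function, Bull. Soc. Math. France 122
(1994), 163--184.

\bibitem{Sch} J.~Scherk, On the monodromy theorem for isolated hypersurface
singularities, Invent. Math. 58 (1980), 289--301.

\bibitem{Schmid} W.~Schmid, Variation of Hodge structure: the singularities of
the period mapping, Invent. Math. 22 (1973), 211--319.

\bibitem{Sn1} C.~Schnell, Residues and filtered $D$-modules, Math. Ann. 354
(2012), 727--763.

\bibitem{Sn2} C.~Schnell, Complex analytic N\'eron models for arbitrary families
of intermediate Jacobians, Invent. Math. 188 (2012), 1--81.

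\bibitem{Sve} S.L.~Svensson, Necessary and sufficient conditions for the
hyperbolicity of polynomials with hyperbolic principal part, Ark. Mat. 8 (1969),
145--162.

\bibitem{Var} A.N.~Varchenko, Asymptotic Hodge structure in the vanishing
cohomology, Math. USSR Izv. 18 (1982), 469--512.

\bibitem{V86} V.A.~Vassiliev, Sharpness and the local Petrovskii condition for
strictly hyperbolic operators with constant coefficients, Math. USSR Izv. 28
(1987), 233--273.

\bibitem{V92} V.A.~Vassiliev, Geometry of local lacunae of hyperbolic operators
with constant coefficients, Russian Acad. Sci. Sb. Math. 75 (1993), 111--123.

\bibitem{APLT} V.A.~Vassiliev, {\it Applied Picard--Lefschetz theory}, Amer.
Math. Soc., 2002.

\bibitem{V16} V.A.~Vassiliev, Local Petrovskii lacunas at parabolic singular
points of wavefronts of strictly hyperbolic PDE's, arXiv:1607.04042.

\bibitem{V20} V.A.~Vassiliev, New examples of irreducible local diffusion of
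hyperbolic PDE's, SIGMA 16 (2020), 009; arXiv:1909.13211.

\bibitem{V25} V.A.~Vassiliev, Complements of discriminants of real parabolic
function singularities. II, arXiv:2512.12738.

\end{thebibliography}

\end{document}
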